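\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\sumstar{\sideset{}{^*}\sum}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\allowdisplaybreaks

\title[Gaussian law for twisted modular $L$-values]{A Gaussian law for three quarters of the second moment of twisted modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11F67, 11L05, 11M06}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic newform, and weight each primitive character $\chi$ modulo a prime $q$ by $|L(\frac12,f\otimes\chi)|^2$. We prove unconditionally that, as $q\to\infty$, the normalized distribution of $\log|L(\frac12,f\otimes\chi)|$ dominates $c_0$ times the standard Gaussian, for an explicit constant $c_0>3/4$. In particular, for every large prime $q$, at least three quarters of the second moment comes from central values of size $(\log q)^{1+o(1)}$. For the $k$th central derivative the constant is at least $1-4^{-k}/(2k+1)$. The proof uses expansion in $\mathrm{SL}_2(\F_q)$ and a reverse H\"older inequality for long Dirichlet polynomials.
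\end{abstract}

\maketitle

\section{Introduction}

Keating and Snaith \cite{KS} conjectured that the logarithms of the central values in a family of $L$-functions are asymptotically normal. For the twists of a newform $f$ by the primitive characters modulo $q$, the conjecture says that $\log|L(\frac12,f\otimes\chi)|$ has mean $0$ and variance $\frac12\log\log q$. It is out of reach, because one cannot rule out that many central values are abnormally small.

Bui, Evans, Lester and Pratt \cite{BELP} avoided small values by weighting each character with a mollified central value. A weight of this kind creates the opposite problem, since a few abnormally large values might carry its mass. To exclude them one normally bounds a higher moment. For the twists of $f$ to a single modulus, no moment beyond the second is known to have the expected size, and so \cite{BELP} assumes the Generalized Riemann Hypothesis (GRH). The weights there are complex. The authors ask for nonnegative weights, and observe that for twists of a newform their method would again need GRH.

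In this article we take the simplest nonnegative weight, $|L(\frac12,f\otimes\chi)|^2$. We show that more than three quarters of its mass obeys the predicted Gaussian law. We use no unproved hypothesis and no average over $q$.

\subsection{Main results}
Fix a newform $f$ of weight $\kappa$ on $\Gamma_0(N)$, with normalized Hecke eigenvalues $\lambda(n)$. Throughout, $q$ is a large prime and $\sum^*$ runs over the primitive characters modulo $q$. The completed $L$-function is
\[
\Lambda(s,f\otimes\chi)=\Big(\frac{q\sqrt N}{2\pi}\Big)^{s-1/2}\frac{\Gamma(s+\frac{\kappa-1}2)}{\Gamma(\frac\kappa2)}L(s,f\otimes\chi).
\]
For a fixed integer $k\ge0$ put
\[
L_k(\chi)=(\log q)^{-k}\Lambda^{(k)}(\tfrac12,f\otimes\chi),
\]
so that $L_0(\chi)=L(\frac12,f\otimes\chi)$. Define a probability measure on the primitive characters by
\[
\mu_k(\mathcal S)=\sumstar_{\chi\in\mathcal S}|L_k(\chi)|^2\bigg/\sumstar_{\chi\bmod q}|L_k(\chi)|^2 .
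\]

Our constants come from the usual model for the prime factors of an integer. Let $t_1>t_2>\cdots$ be the points of a Poisson process on $(0,1]$ with intensity $dt/t$, and let $S=\sum_i t_i$. Let $\mathcal A$ be the event
\[
t_1+\cdots+t_{i-1}+2t_i<1\qquad\text{for all } i\ge1 .
\]
With $\gamma$ denoting Euler's constant, set
\begin{equation}\label{eq:ck}
c_k=(2k+1)\,e^{\gamma}\,\E\big((1-S)^{2k}\one_{\mathcal A}\big).
\end{equation}

\begin{theorem}\label{thm:main}
Let $k\ge 0$ and $-\infty\le a<b\le\infty$ be fixed. As $q\to\infty$ through the primes,
\[
\mu_k\bigg(\bigg\{\chi:\ \frac{\log|L_k(\chi)|-\log\log q}{\sqrt{\frac12\log\log q}}\in(a,b)\bigg\}\bigg)\ge\frac{c_k}{\sqrt{2\pi}}\int_a^be^{-u^2/2}\,du+o(1).
\]
\end{theorem}

\begin{proposition}\label{prop:constants}
Let $E_1(x)=\int_x^\infty e^{-t}\,dt/t$. Then
\[
c_0=\bigg(\int_0^\infty x\,e^{E_1(x)-x}\,dx\bigg)^{-1}>\frac34,
\qquad\text{and}\qquad
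c_k\ge1-\frac{4^{-k}}{2k+1}\quad(k\ge1).
\]
\end{proposition}

Numerically $c_0$ is about $0.765$, while $c_1\ge\frac{11}{12}$ and $c_2\ge\frac{79}{80}$.

Theorem \ref{thm:main} falls short of what one would like in two ways. The expected result is an asymptotic formula with $1$ in place of $c_k$. Also, the theorem concerns a single form, and it does not remove GRH from the joint central limit theorem of \cite{BELP} for two forms. The obstruction is described in Section \ref{sec:outline}.

\subsection{Applications}
An asymptotic formula for a moment does not say which values produce it. The first corollary locates most of the second moment.

\begin{corollary}\label{cor:mass}
Let $\varepsilon>0$. For every sufficiently large prime $q$, the characters with
\[
(\log q)^{1-\varepsilon}\le|L(\tfrac12,f\otimes\chi)|\le(\log q)^{1+\varepsilon}
\]
contribute at least three quarters of $\sum^*_{\chi}|L(\frac12,f\otimes\chi)|^2$.
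\end{corollary}

For derivatives of slowly growing order we obtain a full central limit theorem with a nonnegative weight.

\begin{corollary}\label{cor:clt}
For fixed $k,a,b$, the measure in Theorem \ref{thm:main} differs from $\frac1{\sqrt{2\pi}}\int_a^be^{-u^2/2}\,du$ by at most $1-c_k+o(1)$. If $k=k(q)\to\infty$ sufficiently slowly, the difference is $o(1)$ for all $a<b$.
\end{corollary}

\subsection{Discussion of past work}
Fazzari \cite{F1,F2} proved central limit theorems for $\log|\zeta(\frac12+it)|$ with the weights $|\zeta(\frac12+it)|^2$ and $|\zeta(\frac12+it)|^4$, assuming the Riemann Hypothesis. Our measure $\mu_0$ is the analogue of the second weight. Weighted central limit theorems at the central point were proved in \cite{BELP}, and more recently by Bui, Florea and Milinovich \cite{BFM} for several Dirichlet $L$-functions. A proof of GRH for Dirichlet $L$-functions has been announced (see \cite{Liu}). That statement does not cover $L(s,f\otimes\chi)$, and we do not use it.

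The leading term of the second moment in our family is known (see \cite{GKR}). A power saving follows from the work of Kowalski, Michel and Sawin \cite{KMS} and of Blomer et al.\ \cite{BFK}. We need only the leading term, which comes out of our argument for every $k$.

Lower bounds obtained by correlating an $L$-function with a Dirichlet polynomial appear in the work of Rudnick and Soundararajan \cite{RuS} and of Heap and Soundararajan \cite{HS}. Lower bounds by a multiple of the Gaussian were proved in other settings by Radziwi{\l}{\l} and Soundararajan (see \cite{RS} and the account in \cite[Section 1.3]{BELP}) and by Arguin and Bailey \cite{AB}. A test polynomial of length $q^\theta$ sees only a proportion $\theta$ of our second moment. The usual control through its fourth moment requires $\theta\le\frac12$. The new feature here is a test polynomial of length almost $q$ whose large values can still be controlled.

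We borrow three further ideas. The comparison with a random model follows \cite{BELP}. The use of expansion in $\mathrm{SL}_2(\F_q)$ to bound bilinear forms in Kloosterman sums is due to Shkredov \cite{Sh}, and rests on work of Helfgott \cite{H} and of Bourgain and Gamburd \cite{BG}. Lemma \ref{lem:bilinear} is an estimate of this kind, which we prove in the form we need. Finally, condition \eqref{eq:support} below and the adjoint equation in Section \ref{sec:constants} come from the Rosser--Iwaniec sieve \cite[Chapter 11]{FI}.

\subsection{Outline of the proof}\label{sec:outline}
Take $k=0$. The approximate functional equation writes $L_0$ as $A+\epsilon_\chi\overline A$, where $A$ has length about $q$ and $\epsilon_\chi$ is the root number. Expansion shows that the two halves are almost orthogonal, even when their coefficients are altered arbitrarily. So if $B$ is any part of $A$, we can compute the correlation of $L_0$ with $B+\epsilon_\chi\overline B$.

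We need a large part $B$ whose mean square is not carried by exceptional characters. Roughly speaking, we keep the integers $n=p_1\cdots p_r$, with $p_1\ge\cdots\ge p_r$, such that
\begin{equation}\label{eq:support}
p_1\cdots p_{i-1}\,p_i^2<q\qquad(1\le i\le r).
\end{equation}
Let $P_i$ be a sum over primes of about the size of $p_i$. The fourth moment of $P_1\cdots P_r$ is generally unknown. However, \eqref{eq:support} lets us bound the mean of $|P_1\cdots P_{i-1}|^2|P_i|^4$ for every $i$. Applying Cauchy--Schwarz $r$ times, we find that a set of characters of measure $\alpha$ contributes $O(\alpha^{2^{-r}})$ to the mean of $|P_1\cdots P_r|^2$. The integers satisfying \eqref{eq:support} account for a proportion $c_0$ of the second moment.

Most of what is lost comes from integers with a prime factor larger than $\sqrt q$. These account for the proportion $\log2-\frac12=0.193\ldots$, and for sums over such primes orthogonality controls no moment beyond the second. Thus the method cannot give a constant above $0.807$.

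\subsection{Organization of the paper}
Section \ref{sec:reduction} reduces averages over characters to a random model, which is evaluated in Section \ref{sec:random}. Section \ref{sec:upper} treats the exceptional characters. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}, and Proposition \ref{prop:constants} in Section \ref{sec:constants}.

\section{Reduction to a random model}\label{sec:reduction}

Fix $0<\delta<\frac1{10}$. We let $q\to\infty$ first and $\delta\to0$ at the end. Implied constants may depend on $f$ and $k$, and depend on $\delta$ only where this is shown. Terms $o(1)$ refer to $q\to\infty$ with all other parameters fixed. We write
\[
\av{F}=\frac1{q-1}\sumstar_{\chi\bmod q}F(\chi).
\]

We use Deligne's bound $|\lambda(n)|\le d(n)$ and the estimates
\begin{equation}\label{eq:RS}
\sum_{n\le x}\lambda(n)^2\sim\mathfrak r x,\qquad\sum_{p\le x}\frac{\lambda(p)^2}p=\log\log x+b_f+o(1)\qquad(x\to\infty).
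\end{equation}
Here $\mathfrak r>0$ is the residue of $\sum\lambda(n)^2n^{-s}$ at $s=1$, and $b_f$ is a constant. These follow from Rankin--Selberg theory and the prime number theorem for $L(s,f\otimes f)$ (see \cite[Chapter 2]{BFK}). The second estimate shows that the Euler product of $\zeta(s)^{-1}\sum\lambda(n)^2n^{-s}$ converges at $s=1$. Hence, by Mertens' theorem,
\begin{equation}\label{eq:mertens}
\prod_{p\le x}\sum_{i\ge0}\frac{\lambda(p^i)^2}{p^i}\sim\mathfrak r\,e^{\gamma}\log x.
\end{equation}

\subsection{Cancellation from the root number}
We quote the flattening lemma of Bourgain and Gamburd \cite[Proposition 2]{BG}.

\begin{lemma}\label{lem:BG}
For $0<\beta<\frac34$ there is $\beta'>0$ such that the following holds for all large primes $q$. Let $\nu$ be a symmetric probability measure on $\mathrm{SL}_2(\F_q)$ that gives mass less than $q^{-\beta}$ to every left coset of every proper subgroup. If $\|\nu\|_2>q^{-3/2+\beta}$, then $\|\nu*\nu\|_2<q^{-\beta'}\|\nu\|_2$.
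\end{lemma}

Let $t\in\F_q^\times$ and $H=\lceil q^{\delta/2}\rceil$. Put
\[
u_h=\begin{pmatrix}1&h\\0&1\end{pmatrix},\qquad l_h=\begin{pmatrix}1&0\\th&1\end{pmatrix}.
\]
These matrices act on $\mathbb P^1(\F_q)$ by fractional linear transformations.

\begin{lemma}\label{lem:expansion}
There is $c=c(\delta)>0$ such that, uniformly in $t$, every function $\phi$ on $\mathbb P^1(\F_q)$ with sum zero satisfies
\[
\Big\|\frac1{H^2}\sum_{1\le h,h'\le H}\phi\circ(u_hl_{h'})\Big\|_2\ll_\delta q^{-c}\|\phi\|_2 .
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the law of $u_hl_{h'}$, with $h,h'$ uniform in $\{1,\dots,H\}$. We claim that $\sigma(gG_0)\le1/H$ for every coset of a proper subgroup $G_0$. The upper and lower unipotent subgroups $U^+$ and $U^-$ have prime order and generate $\mathrm{SL}_2(\F_q)$. If $G_0\cap U^-$ is trivial, then for each $h$ at most one $h'$ has $u_hl_{h'}\in gG_0$. Otherwise $U^-\subset G_0$, so that $G_0\cap U^+$ is trivial. The condition then becomes $u_h\in gG_0$, which holds for at most one $h$. This proves the claim.

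Let $\nu_0$ be the law of $g_1^{-1}g_2$, where $g_1,g_2$ are independent with law $\sigma$, and put $\nu_{j+1}=\nu_j*\nu_j$. Each $\nu_j$ is symmetric and inherits the bound $1/H$ on cosets. Lemma \ref{lem:BG} with $\beta=\delta/4$ therefore gives some $j\ll_\delta1$ with $\|\nu_j\|_2\le q^{-3/2+\beta}$.

A nontrivial irreducible representation $\pi$ of $\mathrm{SL}_2(\F_q)$ has dimension at least $(q-1)/2$. By Plancherel's formula,
\[
\|\pi(\sigma)\|^{2^{j+1}}=\|\pi(\nu_j)\|\le\Big(\frac{2q^3}{q-1}\Big)^{1/2}\|\nu_j\|_2\ll q^{-1/4}.
\]
The space of functions with sum zero has no nonzero invariant vector, and the lemma follows.
\end{proof}

For a Dirichlet polynomial $F(\chi)=\sum_n\alpha_n\chi(n)$ write $\|F\|^2=\sum_n|\alpha_n|^2$. Let $\tau(\chi)$ be the Gauss sum.

\begin{lemma}\label{lem:bilinear}
There is $c=c(\delta)>0$ such that, for all Dirichlet polynomials $F,G$ of length at most $q^{1-\delta}$ and all $t\in\F_q^\times$,
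\[
\av{\,\overline{\chi(t)\tau(\chi)^2}\,q^{-1}F(\chi)G(\chi)}\ll_\delta q^{-c}\|F\|\,\|G\|.
\]
\end{lemma}

\begin{proof}
Put $\widetilde F(x)=\sum_n\alpha_ne^{-2\pi inx/q}$ for $x\in\F_q$, and $\widetilde F(\infty)=0$. Define $\widetilde G$ in the same way. Then $\widetilde F$ has sum zero and $\|\widetilde F\|_2=\sqrt q\,\|F\|$. For every $\chi$ modulo $q$ we have $\overline{\tau(\chi)}F(\chi)=\sum_{x\in\F_q^\times}\overline{\chi}(x)\widetilde F(x)$.

Including the principal character costs $O(q^{-1}\|F\|\|G\|)$. By orthogonality the average then equals
\[
\frac1q\sum_{x\in\mathbb P^1(\F_q)}\widetilde F(x)\,G^*(x),\qquad\text{where } G^*(x)=\widetilde G\Big(\frac1{tx}\Big).
\]
For $|h|\le H$, Parseval's identity gives $\|\widetilde F\circ u_h-\widetilde F\|_2\ll q^{-\delta/2}\|\widetilde F\|_2$. Since $G^*(l_hx)=\widetilde G(\frac1{tx}+h)$, we also have $\|G^*\circ l_h-G^*\|_2\ll q^{-\delta/2}\|G^*\|_2$. So, up to an error $O(q^{-\delta/2}\|F\|\|G\|)$, the average is
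\[
\frac1{qH^2}\sum_{1\le h,h'\le H}\sum_x\widetilde F(u_hx)\,G^*(l_{-h'}x)
=\frac1{qH^2}\sum_{1\le h,h'\le H}\sum_x\widetilde F(u_hl_{h'}x)\,G^*(x).
\]
Now apply Cauchy--Schwarz and Lemma \ref{lem:expansion}.
\end{proof}

\subsection{The random model}
Let the $X(p)$ be independent and uniformly distributed on the unit circle, and extend $X$ completely multiplicatively. We write $F(X)$ for the result of replacing $\chi$ by $X$, so that $\E|F(X)|^2=\|F\|^2$. Inside an expectation we usually omit $X$. Orthogonality gives
\begin{equation}\label{eq:parseval}
\av{|F|^2}\le\|F\|^2
\end{equation}
whenever the integers in the support of $F$ are distinct modulo $q$.

Let $y=q^{1/(\log\log q)^3}$, and let $\mathcal P_0$ be the set of primes in $(\log q,y]$. Put
\[
P(\chi)=\sum_{p\in\mathcal P_0}\frac{\lambda(p)\chi(p)}{\sqrt p},\qquad v=\sum_{p\in\mathcal P_0}\frac{\lambda(p)^2}p,\qquad Y=\frac{\re P-v}{\sqrt{v/2}}.
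\]
By \eqref{eq:RS},
\begin{equation}\label{eq:v}
v=\log\log q-4\log\log\log q+O(1).
\end{equation}

The root number of $f\otimes\chi$ is $\epsilon(f)\chi(N)\tau(\chi)^2/q$, where $\epsilon(f)=\pm1$ is the root number of $f$ (see \cite[Chapter 2]{BFK}). Let $\epsilon_\chi$ be this number multiplied by $(-1)^k$. For a Dirichlet polynomial $F$ define
\[
F^\sharp(\chi)=F(\chi)+\epsilon_\chi\overline{F(\chi)}.
\]
Then
\begin{equation}\label{eq:sharp}
F^\sharp\,\overline{G^\sharp}=2\re\big(F\overline G\big)+2\re\big(\overline{\epsilon_\chi}\,FG\big).
\end{equation}

\begin{lemma}\label{lem:match}
Let $F,G$ have length at most $q^{1-\delta}$, and suppose that $\|F\|,\|G\|\le q^{o(1)}$. For each fixed integer $j\ge0$,
\[
\av{F^\sharp\,\overline{G^\sharp}\,Y^j}=2\re\E\big(F\overline G\,Y^j\big)+o(1).
\]
\end{lemma}

\begin{proof}
Since $y=q^{o(1)}$, we can write $Y^j=\sum_{t\in\F_q^\times}\beta_t\overline\chi(t)$ with $\sum_t|\beta_t|\le q^{o(1)}$. By Lemma \ref{lem:bilinear}, the second term in \eqref{eq:sharp} contributes $o(1)$.

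For the first term, expand $Y^j$ into monomials $P^{i}\overline P{}^{i'}$. The polynomials $FP^{i}$ and $GP^{i'}$ have length at most $q^{1-\delta/2}$ and norm at most $q^{o(1)}$. Their inner product over all characters therefore agrees with that in the random model. By Cauchy--Schwarz, the principal character contributes at most $q^{-\delta/2+o(1)}$.
\end{proof}

Put $w(n)=(1-\log n/\log q)^k$ and
\[
A(\chi)=\sum_{n\le q^{1-\delta}}\frac{\lambda(n)w(n)\chi(n)}{\sqrt n}.
\]

\begin{lemma}\label{lem:afe}
For large $q$ we have $\av{|L_k-A^\sharp|^2}\ll\delta\log q$. Moreover,
\begin{equation}\label{eq:second}
\av{|L_k|^2}\sim\frac{2\,\mathfrak r\log q}{2k+1}.
\end{equation}
\end{lemma}

\begin{proof}
Cauchy's formula and the functional equation give $L_k=A_0^\sharp$, where $A_0=\sum_n\lambda(n)V(n)\chi(n)/\sqrt n$ and
\[
V(n)=\frac{k!}{(\log q)^k}\,\frac1{2\pi i}\int_{(2)}\Big(\frac{q\sqrt N}{2\pi n}\Big)^s\,\frac{\Gamma(s+\frac\kappa2)}{\Gamma(\frac\kappa2)}\,\frac{ds}{s^{k+1}}.
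\]
Clearly $V(n)\ll(q/n)^2$. For $n<q$, moving the contour to $\re s=-\frac12$ gives
\[
V(n)=w(n)+O\big((\log q)^{-1}+(n/q)^{1/2}\big).
\]
By \eqref{eq:RS} and \eqref{eq:parseval}, the terms of $A_0-A$ with $n<q$ have mean square $O(1+\delta\log q)$. For each $j\ge1$, the terms with $jq<n<(j+1)q$ have mean square $O(j^{-4})$. The triangle inequality proves the first claim.

By Lemma \ref{lem:match} and partial summation,
\[
\av{|A^\sharp|^2}=2\|A\|^2+o(1)\sim2\,\mathfrak r\log q\int_0^{1-\delta}(1-x)^{2k}\,dx.
\]
Since $\delta$ is arbitrary, \eqref{eq:second} follows.
\end{proof}

\section{A random computation}\label{sec:random}

Our test polynomial is a product $B=RDC$, whose factors involve disjoint sets of primes.

For the primes in $\mathcal P_0$, take $\ell=\lfloor(\log\log q)^2\rfloor$ and
\[
R=\sum_{0\le i\le\ell}\frac{P^i}{i!}.
\]
This has length at most $y^\ell\le q^{1/\log\log q}$.

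Next let $\theta_j=(1+\delta)^{1-j}$ for $j\ge1$, and choose $J$ so that $\eta=\theta_{J+1}$ lies in $[\delta^2/2,\delta^2]$. Let $\mathcal Q$ be the set of primes $p\le q^\eta$ that are not in $\mathcal P_0$. Put
\[
D(\chi)=\sum_{\substack{m\le q^\delta\\p\mid m\Rightarrow p\in\mathcal Q}}\frac{\lambda(m)\chi(m)}{\sqrt m}.
\]

Finally, for $1\le j\le J$ let $\mathcal P_j$ be the set of primes in $(q^{\theta_{j+1}},q^{\theta_j}]$, and put $P_j(\chi)=\sum_{p\in\mathcal P_j}\lambda(p)\chi(p)/\sqrt p$. A \emph{type} is a tuple $\mathbf j=(j_1,\dots,j_r)$ with $r\ge0$ and $1\le j_1\le\cdots\le j_r\le J$. Write $\theta(\mathbf j)=\sum_i\theta_{j_i}$, and let $\mathbf j!$ be the product of the factorials of the multiplicities of its entries. Call $\mathbf j$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
\theta_{j_1}+\cdots+\theta_{j_{i-1}}+2\theta_{j_i}\le1-3\delta\qquad(1\le i\le r).
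\end{equation}
An admissible type has $r\le1/\eta$, so there are $O_\delta(1)$ of them. Define
\[
C=\sum_{\mathbf j\text{ admissible}}\frac{(1-\theta(\mathbf j))^k}{\mathbf j!}\,P_{j_1}\cdots P_{j_r}.
\]
Thus $B=RDC$ has length at most $q^{1-2\delta+o(1)}$.

Let $m_j$ be the $j$th moment of a standard Gaussian.

\begin{proposition}\label{prop:random}
There is a real number $M=\|B\|^2+O(\delta\log q)$ such that, for each fixed $j\ge0$,
\begin{equation}\label{eq:randommoments}
\E\big(|B|^2Y^j\big)=(m_j+o(1))\|B\|^2,\qquad\E\big(A\overline B\,Y^j\big)=m_jM+o(\log q).
\end{equation}
Moreover, $\|B\|^2\ll\log q$ and
\begin{equation}\label{eq:normB}
\liminf_{\delta\to0}\ \liminf_{q\to\infty}\ \frac{\|B\|^2}{\mathfrak r\log q}\ge\frac{c_k}{2k+1}.
\end{equation}
\end{proposition}

\subsection{Estimates for primes in $\mathcal P_0$}
Let
\[
Z(X)=\prod_{p\in\mathcal P_0}\sum_{i\ge0}\frac{\lambda(p^i)X(p)^i}{p^{i/2}}.
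\]
The multinomial theorem gives $\|P^i\|^2\le i!\,v^i$, and distinct powers of $P(X)$ are orthogonal.

\begin{lemma}\label{lem:small}
For fixed $j\ge0$, both $\E(|R|^2Y^j)$ and $\E(Z\overline R\,Y^j)$ equal $(m_j+o(1))e^v$.
\end{lemma}

\begin{proof}
We have $\E|R-e^P|^2\le\sum_{i>\ell}v^i/i!\ll e^{-\ell}$. By independence, the fourth moments of $Z$, $e^{|P|}$ and $Y^j$ are at most $(\log q)^{O(1)}$. Since $|R|\le e^{|P|}$, H\"older's inequality lets us replace $R$ by $e^P$ with an error $o(1)$.

Let $Z'$ denote either $Z$ or $e^P$. Its factor at $p$ is
\[
1+\frac{\lambda(p)X(p)}{\sqrt p}+\frac{\alpha_pX(p)^2}p+O(p^{-3/2}),
\]
where $\alpha_p\ll1$ is a constant. Uniformly for complex $|z|\le1$, it follows that
\begin{align*}
\E\big(Z'\,\overline{e^P}\,e^{z\re P}\big)&=\prod_{p\in\mathcal P_0}\Big(1+\Big(1+\frac z2\Big)^2\frac{\lambda(p)^2}p+O(p^{-3/2})\Big)\\
&=\exp\Big(\Big(1+\frac z2\Big)^2v+o(1)\Big).
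\end{align*}
Taking $z=s/\sqrt{v/2}$ gives $\E(Z'\,\overline{e^P}e^{sY})=e^{v+s^2/2+o(1)}$, uniformly for $|s|\le1$. The lemma follows from Cauchy's formula.
\end{proof}

\subsection{Estimates for primes in $\mathcal Q$}
Let $\Pi=\prod_{p\in\mathcal Q}\sum_i\lambda(p^i)^2p^{-i}$. Then
\[
0\le\Pi-\|D\|^2\le\sum_{p\mid m\Rightarrow p\in\mathcal Q}\frac{\lambda(m)^2}m\,\frac{\log m}{\delta\log q}\ll\frac{\Pi}{\delta\log q}\sum_{p\le q^\eta}\frac{\log p}p\ll\delta\,\Pi.
\]
The corresponding product over $\mathcal P_0$ is $e^{v+o(1)}$. So \eqref{eq:mertens} gives, for large $q$,
\begin{equation}\label{eq:normD}
e^v\|D\|^2=(1+O(\delta))\,\mathfrak r\,e^\gamma\eta\log q.
\end{equation}

\subsection{Estimates for primes $p>q^\eta$}
Write $C=\sum_nc(n)\chi(n)/\sqrt n$. Say that $n$ has type $\mathbf j$ if $n=p_1\cdots p_r$ with $p_i\in\mathcal P_{j_i}$. If $n$ is squarefree and of admissible type $\mathbf j$, then
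\begin{equation}\label{eq:cn}
c(n)=(1-\theta(\mathbf j))^k\lambda(n).
\end{equation}
The other $n$ in the support of $C$ have $c(n),\lambda(n)\ll_\delta1$, and the sum of their reciprocals is $O(q^{-\eta}\log q)$. They are negligible below.

Let $\Delta=\log(1+\delta)$, so that $\eta=e^{-J\Delta}$. By \eqref{eq:RS} we have $\|P_j\|^2=\Delta+o(1)$. Hence
\begin{equation}\label{eq:type}
\sum_{n\text{ squarefree of type }\mathbf j}\frac{\lambda(n)^2}n=\frac{\Delta^r}{\mathbf j!}+o(1).
\end{equation}

Now consider the Poisson process $(t_i)$. The numbers of its points in the intervals $(\theta_{j+1},\theta_j]$ are independent Poisson variables of mean $\Delta$. The points in $(\eta,1]$ therefore determine a random type $\mathbf J$, and
\[
\mathbb P(\mathbf J=\mathbf j)=\eta\,\Delta^r/\mathbf j!.
\]
From \eqref{eq:cn} and \eqref{eq:type} we obtain
\begin{equation}\label{eq:normC}
\eta\|C\|^2=\E\big((1-\theta(\mathbf J))^{2k}\one_{\mathbf J\text{ admissible}}\big)+o(1).
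\end{equation}

\subsection{Proof of Proposition \ref{prop:random}}
The variables $D(X)$, $C(X)$ and the pair $(R(X),Y(X))$ are independent. So Lemma \ref{lem:small} gives the first formula in \eqref{eq:randommoments}, and also $\|B\|^2\sim e^v\|D\|^2\|C\|^2$. By \eqref{eq:normD} and \eqref{eq:normC}, for large $q$,
\[
\frac{\|B\|^2}{\mathfrak r\log q}=e^\gamma\,\E\big((1-\theta(\mathbf J))^{2k}\one_{\mathbf J\text{ admissible}}\big)+O(\delta).
\]
In particular $\|B\|^2\ll\log q$.

The variable $S$ has a density (see Section \ref{sec:constants}), so $S<1$ almost surely on $\mathcal A$. The sequence $t_1+\cdots+t_{i-1}+2t_i$ tends to $S$, and so its supremum is then less than $1$. Passing to $\mathbf J$ increases each point in $(\eta,1]$ by a factor of at most $1+\delta$. Hence, almost surely on $\mathcal A$, the type $\mathbf J$ is admissible for all small $\delta$, and $\theta(\mathbf J)\to S$ as $\delta\to0$. Fatou's lemma and \eqref{eq:ck} give \eqref{eq:normB}.

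It remains to evaluate $\E(A\overline B\,Y^j)$. The only terms of $A$ that contribute have index $n_0mn$, where $m$ and $n$ lie in the supports of $D$ and $C$, and $n_0\le y^{\ell+j}$ is composed of primes in $\mathcal P_0$. All such products are below $q^{1-\delta}$, so the cutoff in $A$ plays no role.

For these terms $w(n_0mn)=w(mn)+o(1)$ uniformly. By Cauchy--Schwarz, replacing $w(n_0mn)$ with $w(mn)$ changes the expectation by
\[
o\big((\log q)^{1/2}\big)\cdot\big(\E|B|^2Y^{2j}\big)^{1/2}=o(\log q).
\]
We may then drop the bound on $n_0$, as the added terms contribute nothing. By independence and Lemma \ref{lem:small}, the second formula in \eqref{eq:randommoments} holds with
\[
M=e^v\sum_{\substack{m\le q^\delta\\p\mid m\Rightarrow p\in\mathcal Q}}\ \sum_n\frac{\lambda(m)^2\lambda(n)c(n)w(mn)}{mn}.
\]
For $n$ of type $\mathbf j$ we have $w(mn)=(1-\theta(\mathbf j))^k+O(\delta)$. Also $\sum_{\mathbf j}\Delta^r/\mathbf j!\le1/\eta$. So \eqref{eq:cn} and \eqref{eq:type} show that
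\[
M=e^v\|D\|^2\big(\|C\|^2+O(\delta/\eta)\big).
\]
By \eqref{eq:normD}, this is $\|B\|^2+O(\delta\log q)$. \qed

\section{Upper bounds for exceptional characters}\label{sec:upper}

Let $W=(\log\log q)^{1/4}$. Let $\mathcal E$ be the set of primitive characters satisfying at least one of
\[
|P(\chi)|>\ell/10,\qquad|D(\chi)|>e^{W/4},\qquad|C(\chi)|>e^{W/4}.
\]
The following proposition takes the place of a bound for a higher moment of $L_k$.

\begin{proposition}\label{prop:exceptional}
We have $\av{|B|^2\one_{\mathcal E}}=o(\log q)$.
\end{proposition}

\begin{proof}
Define a measure on the primitive characters by
\[
\omega(\mathcal S)=\av{|RD|^2\one_{\mathcal S}}\big/\log q.
\]
We must show that $\int_{\mathcal E}|C|^2\,d\omega=o(1)$.

We first prove that $\omega(\mathcal E)=o(1)$. The polynomials $PRD$, $RD^2$ and $RDC$ have length less than $q$, so \eqref{eq:parseval} applies to each. We have
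\[
\|PR\|^2\le\sum_{i\ge0}\frac{(i+1)!\,v^{i+1}}{i!^2}=v(v+1)e^v.
\]
Also, since $\sum_{p\in\mathcal Q}1/p\ll\log\log\log q$, Deligne's bound gives
\[
\|D^2\|^2\le\prod_{p\in\mathcal Q}\Big(1+O\Big(\frac1p\Big)\Big)\le(\log\log q)^{O(1)}.
\]
With \eqref{eq:v}, \eqref{eq:normD} and Proposition \ref{prop:random}, these bounds yield
\[
\int|P|^2\,d\omega\ll v^2,\qquad\int|D|^2\,d\omega\ll(\log\log q)^{O(1)},\qquad\int|C|^2\,d\omega\ll1.
\]
Chebyshev's inequality now gives $\omega(\mathcal E)=o(1)$.

Fix an admissible type $(j_1,\dots,j_r)$. Put $F_0=1$ and $F_i=P_{j_1}\cdots P_{j_i}$. By \eqref{eq:admissible}, the polynomial $RDF_{i-1}P_{j_i}^2$ has length at most $q^{1-2\delta+o(1)}$ for $1\le i\le r$. Every fixed moment of $P_j(X)$ is bounded, since $\|P_j^n\|^2\le n!\,\|P_j\|^{2n}$. Hence \eqref{eq:parseval} and independence give
\[
\int|F_{i-1}|^2|P_{j_i}|^4\,d\omega\le\frac{\|R\|^2\|D\|^2}{\log q}\,\E\big(|F_{i-1}|^2|P_{j_i}|^4\big)\ll_\delta1.
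\]
By Cauchy--Schwarz,
\begin{align*}
\int_{\mathcal E}|F_i|^2\,d\omega&\le\bigg(\int|F_{i-1}|^2|P_{j_i}|^4\,d\omega\bigg)^{1/2}\bigg(\int_{\mathcal E}|F_{i-1}|^2\,d\omega\bigg)^{1/2}\\
&\ll_\delta\bigg(\int_{\mathcal E}|F_{i-1}|^2\,d\omega\bigg)^{1/2}.
\end{align*}
Iterating this inequality, we obtain
\[
\int_{\mathcal E}|P_{j_1}\cdots P_{j_r}|^2\,d\omega\ll_\delta\omega(\mathcal E)^{2^{-r}}=o(1).
\]
Since $C$ is a linear combination of $O_\delta(1)$ such products with bounded coefficients, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and the corollaries}\label{sec:proof}

Put $T=B^\sharp$, and let $\Phi$ be the standard Gaussian measure. Since $c_k>0$, \eqref{eq:normB} lets us assume that $\delta$ is so small that $\|B\|^2\asymp\log q$.

\begin{lemma}\label{lem:weighted}
Let $I$ be a fixed compact interval. For large $q$,
\begin{align}
\av{|T|^2\one_I(Y)}&=2\|B\|^2\Phi(I)+o(\log q),\label{eq:TT}\\
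\av{L_k\overline T\,\one_I(Y)}&=2\|B\|^2\Phi(I)+O(\sqrt\delta\log q).\label{eq:LT}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{lem:match} and Proposition \ref{prop:random} give, for each fixed real polynomial $\phi$,
\begin{align*}
\av{|T|^2\phi(Y)}&=2\|B\|^2\int\phi\,d\Phi+o(\log q),\\
\av{A^\sharp\overline T\,\phi(Y)}&=2M\int\phi\,d\Phi+o(\log q).
\end{align*}
By the first formula, all moments of $Y$ under the probability measure proportional to $|T|^2$ tend to those of $\Phi$. By the method of moments, that formula extends to piecewise continuous $\phi$ of polynomial growth. This proves \eqref{eq:TT}.

Given $\varepsilon>0$, choose a polynomial $\phi$ with $\int(\one_I-\phi)^2\,d\Phi<\varepsilon^2$. For large $q$,
\[
\big|\av{A^\sharp\overline T\,(\one_I-\phi)(Y)}\big|\le\av{|A^\sharp|^2}^{1/2}\av{|T|^2(\one_I-\phi)^2(Y)}^{1/2}\ll\varepsilon\log q.
\]
Therefore $\av{A^\sharp\overline T\,\one_I(Y)}=2M\Phi(I)+o(\log q)$. By Lemma \ref{lem:afe} and Cauchy--Schwarz, replacing $A^\sharp$ by $L_k$ costs $O(\sqrt\delta\log q)$. Since $M=\|B\|^2+O(\delta\log q)$, we obtain \eqref{eq:LT}.
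\end{proof}

Let $\mathcal G$ be the set of primitive characters with
\[
e^{\re P(\chi)-W}\le|L_k(\chi)|\le e^{\re P(\chi)+W}.
\]

\begin{lemma}\label{lem:good}
We have $\av{|L_kT|\one_{\mathcal G^c}}=o(\log q)$.
\end{lemma}

\begin{proof}
Since $|T|\le2|B|$, the characters in $\mathcal E$ contribute $o(\log q)$ by Cauchy--Schwarz, \eqref{eq:second} and Proposition \ref{prop:exceptional}.

Outside $\mathcal E$ we have $|P|\le\ell/10$, so that $R=e^P+O((e/10)^\ell)=e^P(1+o(1))$. Thus $|T|\ll e^{\re P+W/2}$. If $|L_k|>e^{\re P+W}$, it follows that $|L_kT|\ll e^{-W/2}|L_k|^2$. If $|L_k|<e^{\re P-W}$, then $|L_kT|\ll e^{-W/2}|R|^2$. Both $\av{|L_k|^2}$ and $\av{|R|^2}$ are $O(\log q)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $I\subset(a,b)$ be a compact interval. Suppose that $\chi\in\mathcal G$ and $Y(\chi)\in I$. Then \eqref{eq:v} gives
\[
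\frac{\log|L_k(\chi)|-\log\log q}{\sqrt{\frac12\log\log q}}=Y(\chi)+o(1),
\]
which lies in $(a,b)$ for large $q$. Using $|L_k|^2\ge2\re(L_k\overline T)-|T|^2$, together with Lemmas \ref{lem:weighted} and \ref{lem:good}, we find that
\begin{align*}
\av{|L_k|^2\one_{\mathcal G}\one_I(Y)}&\ge2\re\av{L_k\overline T\,\one_I(Y)}-\av{|T|^2\one_I(Y)}+o(\log q)\\
&=2\|B\|^2\Phi(I)+O(\sqrt\delta\log q).
\end{align*}
Divide by \eqref{eq:second}, let $q\to\infty$, and then let $\delta\to0$. By \eqref{eq:normB}, the lower limit of the measure in the theorem is at least $c_k\Phi(I)$. Finally let $I$ increase to $(a,b)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:mass} and \ref{cor:clt}]
As $c_0>\frac34$, we can choose $b$ with $c_0\Phi((-b,b))>\frac34$. Theorem \ref{thm:main} with $k=0$ and $a=-b$ then gives Corollary \ref{cor:mass}.

For Corollary \ref{cor:clt}, write $\alpha=\Phi((a,b))$ and apply the theorem to $(a,b)$, $(-\infty,a)$ and $(b,\infty)$. Up to $o(1)$, the measure in question lies between $c_k\alpha$ and $1-c_k(1-\alpha)$. Both numbers are within $1-c_k$ of $\alpha$. Since $c_k\to1$, the last assertion follows from a diagonal argument over intervals with rational endpoints.
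\end{proof}

\section{Proof of Proposition \ref{prop:constants}}\label{sec:constants}

We use two standard facts about the process $(t_i)$ (see \cite{ABT}). First, $t_1$ is uniform on $(0,1)$, and $(t_{i+1}/t_1)_{i\ge1}$ is a copy of the process that is independent of $t_1$. Second, $S$ has the Dickman distribution, whose density equals $e^{-\gamma}$ on $[0,1]$.

\subsection{The case $k\ge1$}
On $\mathcal A$ we have $S\le1$. Moreover,
\[
(2k+1)e^\gamma\,\E\big((1-S)^{2k}\one_{S\le1}\big)=1.
\]
If $\mathcal A$ fails, then some point satisfies $t_i\ge1-S$. We bound the indicator of this event by the number of such points. Mecke's formula for Poisson processes then gives
\begin{align*}
1-c_k&\le(2k+1)\int_{1/2}^1(1-x)^{2k}\int_{1-x}^x\frac{dt}t\,dx\\
&=(2k+1)\int_0^{1/2}\xi^{2k}\log\frac{1-\xi}{\xi}\,d\xi=\int_0^{1/2}\frac{\xi^{2k}}{1-\xi}\,d\xi\le\frac{4^{-k}}{2k+1}.
\end{align*}

\subsection{The value of $c_0$}
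For $s\ge1$, let $g(s)$ be the probability that $t_1+\cdots+t_{i-1}+2t_i<s$ for all $i$. Then $c_0=e^\gamma g(1)$, and $g(s)\to1$ as $s\to\infty$. Conditioning on $t_1$ gives
\[
g(s)=\int_0^{\min(1,s/2)}g\Big(\frac st-1\Big)dt=s\int_{\max(s,2)}^\infty\frac{g(x-1)}{x^2}\,dx.
\]
Hence $g$ is continuous, $g(s)=sg(1)$ on $[1,2]$, and $sg'(s)=g(s)-g(s-1)$ for $s>2$.

Define
\[
\varphi(x)=\exp\Big(\int_0^x\frac{1-e^{-t}}t\,dt\Big)=e^\gamma xe^{E_1(x)},\qquad Q(s)=\int_0^\infty e^{-sx}\varphi(x)\,dx.
\]
Since $x\varphi'(x)=(1-e^{-x})\varphi(x)$, we have $(sQ(s))'=Q(s+1)-Q(s)$. Differentiation now shows that
\[
sQ(s)g(s)-\int_{s-1}^sQ(x+1)g(x)\,dx
\]
is constant for $s\ge2$. As $s\to\infty$ we have $sQ(s)\to1$, so the constant is $1$. Take $s=2$ and use $xQ(x+1)=(x^2Q(x))'$. This gives $g(1)Q(1)=1$, which is the stated formula for $c_0$.

\subsection{The bound $c_0>\frac34$}
Put $\psi(x)=x(e^{E_1(x)}-1)$. Then $\psi(0+)=e^{-\gamma}$ and
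\[
\frac1{c_0}=1+\int_0^\infty e^{-x}\psi(x)\,dx.
\]
Let $a=1/\sqrt2$. For $x\ge0$, the second derivative of $(1+ax)e^{-x}$ is $(1-2a+ax)e^{-x}\ge1-2a$. By Taylor's theorem,
\[
(1+ax)e^{-x}\ge1+(a-1)x+(a^2-a)x^2.
\]
For $x>0$ this rearranges to
\[
\frac{e^{-x}}x\le\frac{e^{-x}(1+a+ax)}{(1+ax)(1+ax-e^{-x})}=-\frac d{dx}\log\frac{1+ax}{1+ax-e^{-x}}.
\]
Integrating from $x$ to $\infty$ gives $e^{E_1(x)}(1+ax-e^{-x})\le1+ax$. This says exactly that $\psi'+a\psi\le0$. Therefore $\psi(x)\le e^{-\gamma-ax}$, and
\[
\frac1{c_0}\le1+\frac{e^{-\gamma}}{1+1/\sqrt2}<1.33<\frac43.
\]
This completes the proof. \qed

\end{document}
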